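\documentclass[12pt,a4paper]{amsart}
\usepackage[top=3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\CP{{\mathbb C}{\mathbb P}}
\def\K{{\mathcal K}}
\def\J{{\mathcal J}}
\def\bJ{{\mathbf J}}
\numberwithin{equation}{section}
\swapnumbers
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Example}[equation]{Example}
\newtheorem{Facts}[equation]{Facts}
\newtheorem{noTitle}[equation]{}

\begin{document}

\title[Hamiltonian circle actions on six-manifolds]{Non-resonant Hamiltonian circle actions on six-manifolds are determined by combinatorial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Karshon's uniqueness theorem to Hamiltonian circle actions with isolated fixed points on compact six-manifolds, under one arithmetic hypothesis: no fixed point has weights $(ib+jc,-b,-c)$ with $i,j,b,c$ positive and $b,c$ coprime. Such an action is determined up to equivariant symplectomorphism by its moment values, its weights, the incidence of its isotropy submanifolds, and its equivariant cohomology in degree two. The number of fixed points and the stabilizers are arbitrary, and nothing is assumed about the symplectomorphism groups of the reduced spaces.

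It follows that cohomologous invariant symplectic forms on such a manifold are equivariantly symplectomorphic, and that only finitely many such manifolds have given weights and moment values.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

How much of a Hamiltonian torus action can be recovered from discrete invariants? A toric action is determined by its moment polytope \cite{De}, and a circle action on a four-manifold by its decorated graph \cite{Ka}. Following Masuda's work on toric manifolds \cite{Ma}, Holm and Kessler \cite{HK} found exactly which part of that graph is recorded by equivariant cohomology. With Tolman, they then showed that equivariant cohomology determines the equivariant diffeomorphism type \cite{HKT}. In all of these results, as in the classification of tall complexity one spaces \cite{KT}, the reduced spaces are points or surfaces.

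Here we take up the next case, in which the reduced spaces are four-dimensional orbifolds. By a \textbf{Hamiltonian $S^1$-manifold} we mean a compact, connected symplectic manifold $(M,\omega)$ with an effective circle action and a moment map $\Phi$, normalized by $\min\Phi=0$. Throughout, $M$ has dimension six and its fixed set $P$ is finite. The \textbf{decorated fixed set} of $M$ is the set $P$ together with
\begin{itemize}
\item the moment value and the three weights of each point;
\item for each $k\geq2$, the partition of $P$ by the connected components of $M^{\Z_k}$; and
\item the image of $H^2_{S^1}(M;\Q)$ in $H^2_{S^1}(P;\Q)=\Q^P$.
\end{itemize}
The first two items are the analogue of Karshon's graph.

A fixed point of index four has weights $(a,-b,-c)$ with $a,b,c>0$. We call it \textbf{resonant} if
$$\gcd(b,c)=1\quad\text{and}\quad a=ib+jc\ \text{ for some integers } i,j\geq1.$$
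We call $M$ \textbf{non-resonant} if it has no resonant fixed point.

\begin{Theorem}\label{main}
Let $(M,\omega)$ and $(M',\omega')$ be six-dimensional Hamiltonian $S^1$-manifolds with isolated fixed points, and assume that $M$ is non-resonant. The following are equivalent.
\begin{enumerate}
\item The decorated fixed sets of $M$ and $M'$ are isomorphic.
\item There is an equivariant diffeomorphism $M\to M'$ that pulls $[\omega']$ back to $[\omega]$.
\item There is an equivariant symplectomorphism $M\to M'$.
\end{enumerate}
If the weights at each fixed point of $M$ are pairwise coprime, these are also equivalent to:
\begin{enumerate}
\item[(4)] There is an isomorphism $H^*_{S^1}(M';\Z)\to H^*_{S^1}(M;\Z)$ of algebras over $H^*_{S^1}(\mathrm{pt};\Z)$ that preserves the equivariant symplectic class and the equivariant Chern classes.
\end{enumerate}
Moreover, every isomorphism as in (1) or (4) is induced by an equivariant symplectomorphism.
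\end{Theorem}

Reversing the circle, one may impose the hypothesis at the points of index two instead.

\begin{Example}\label{ex}
A point with $a<b+c$ is not resonant. So Theorem~\ref{main} applies to semi-free actions, and to the actions with four fixed points on the Fano threefolds $V_5$ and $V_{22}$, for which $a=1$ \cite{To,Mc09}.

It also applies to almost every circle subgroup of the torus acting on any toric six-manifold. Indeed, the weights at a fixed point are three independent linear functions of the generator $\xi\in\Z^3$. Outside an arbitrarily thin cone around the planes where some weight vanishes, the ratios of the weights are bounded, so resonances occur only on finitely many planes. Hence the non-resonant $\xi$ have density one. Any circle action with the decorated fixed set of such a circle therefore extends to a toric action. \hfill$\diamondsuit$
\end{Example}

The closest earlier results are due to Gonz\'alez \cite{Go}, McDuff \cite{Mc09}, and Kessler and Wardenski \cite{KW}. Gonz\'alez introduced the strategy that we follow, which is to extend an isomorphism upwards from the minimum, one critical level at a time. His theorem and its revision in \cite{KW} concern semi-free actions, with fixed components that may have positive dimension. They assume that the reduced spaces are \textbf{rigid}; in particular, the group of homologically trivial symplectomorphisms of each reduced space must be connected. McDuff proved uniqueness for actions with four fixed points by resolving the reduced orbifolds and showing that they are rigid. Rigidity cannot be expected in general, since it already fails for a five-fold blowup of $\CP^2$ \cite{Se}.

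Our main observation is that rigidity is needed only at the very top of the manifold. Between critical levels, an invariant symplectic form determines a path of almost complex structures on one orbifold. Every member of a generic path is tamed by every class that we need (Proposition~\ref{cone}). While we work upwards, the upper end of this path is free. So we can contract the path to its initial point, carrying the symplectic form along (Proposition~\ref{extend}). No two-parameter family of almost complex structures appears. Non-resonance enters when a sphere collapses at a critical level: it says that the sphere becomes an exceptional sphere in a resolution, and so is unique up to isotopy. The four-dimensional techniques come from McDuff's proof that deformation implies isotopy \cite{Mc98}, its relative version by McDuff and Opshtein \cite{MO}, and the study of tame cones by Li and Zhang \cite{LZ,Zh}.

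The method also gives a finiteness theorem that involves no cohomological data. As in \cite{HK}, the finiteness comes from an intersection form of signature $(1,n)$.

\begin{Theorem}\label{finite}
Up to equivariant symplectomorphism, only finitely many non-resonant six-dimensional Hamiltonian $S^1$-manifolds with isolated fixed points have a given list of moment values and weights.
\end{Theorem}

We prove Theorem~\ref{main} in Section~\ref{s:proof} and Theorem~\ref{finite} in Section~\ref{s:finite}. We do not treat resonant actions, and we do not characterize the decorated fixed sets that occur.

\section{Reduced spaces of Hamiltonian circle actions on six-manifolds}

Write $M^{\leq t}=\Phi^{-1}(-\infty,t]$, and similarly $M^{\geq t}$. An \textbf{isomorphism} of such sets is an equivariant symplectomorphism that intertwines the moment maps.

\begin{noTitle}\label{morse}{\bf Equivariant Morse theory.}
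We use two standard facts \cite{Ki}, which hold over $\Z$ because the fixed points are isolated.
\begin{enumerate}
\item Let $N$ be $M^{\leq t}$ or $M^{\geq t}$, with $t$ regular. Then $H^*_{S^1}(M)\to H^*_{S^1}(N)$ is surjective and $H^*_{S^1}(N)\to H^*_{S^1}(N\cap P)$ is injective.
\item The restrictions to $p\in P$ of the classes that vanish at all lower fixed points form the ideal generated by the equivariant Euler class of the negative weight space at $p$.
\end{enumerate}
\end{noTitle}

\begin{noTitle}{\bf Regular levels.}
For regular $t$, the reduced space $X_t=\Phi^{-1}(t)/S^1$ is a four-dimensional orbifold with a symplectic form $\omega_t$. The image $\Delta\subset X_t$ of the non-free orbits is a finite union of points and two-dimensional suborbifolds; we call the latter \textbf{isotropy curves}. A \textbf{stratum} is a connected component of the set of orbits with a given stabilizer. The theorems of Darboux and Moser, the symplectic neighbourhood theorem, and the extension of isotopies of symplectic submanifolds hold for orbifolds, with the usual proofs.
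\end{noTitle}

\begin{noTitle}\label{crit}{\bf Critical levels.}
Fix an equivariant Darboux chart at each fixed point, and an invariant metric that is Euclidean in these charts. Let $\lambda$ be a non-extremal critical value. We say that $t<\lambda$ is \textbf{close} to $\lambda$ if $[t,\lambda)$ contains no critical value and the descending discs of the fixed points at level $\lambda$ stay inside the charts down to level $t$. These discs trace out a set $A\subset X_t$. A fixed point of index two contributes a point to $A$. A fixed point with weights $(a,-b,-c)$ contributes a \textbf{descending sphere} $C=\CP(b,c)$, with normal orbibundle $\mathcal O(-a)$.

The gradient flow identifies $X_u$ with $X_t$ for $t\leq u<\lambda$, and $X_\lambda\smallsetminus P$ with $X_t\smallsetminus A$. In the charts, this flow is part of a holomorphic $\C^\times$-action. So a neighbourhood of $A$ has a \textbf{standard} complex structure, tamed by all the forms $\omega_u$. The space $X_\lambda$ is obtained from $X_t$ by contracting the descending spheres. Near a fixed point with weights $\pm(a,-b,-c)$ it is the complex orbifold $\C^2/\Z_a$. The form $\omega_\lambda$ need not be smooth at this point. On a punctured neighbourhood it equals $dd^c\varphi$, where the bounded function $\varphi$ is induced by a multiple of $|z|^2$.
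\end{noTitle}

\begin{noTitle}{\bf Fields.}
Let $\xi$ be the vector field generating the action. A \textbf{field} is a continuous invariant complex structure $\bJ$ on the bundle $\ker d\Phi/\R\xi$ over an invariant subset of $M\smallsetminus P$. It amounts to an almost complex structure on each reduced space. A closed invariant two-form $\sigma$ with moment map $\Phi$ descends to this bundle, and it is nondegenerate at a point of $M\smallsetminus P$ exactly if it is nondegenerate on the fibre there. This holds in particular if $\sigma$ \textbf{tames} $\bJ$, that is, if $\sigma(v,\bJ v)>0$ for $v\neq0$. Adding $d\beta$ to $\sigma$, for a basic one-form $\beta$, does not change the moment map.
\end{noTitle}

Call two invariant symplectic forms with moment map $\Phi$ \textbf{isotopic} if they differ by an equivariant isotopy that preserves $\Phi$.

\begin{Lemma}\label{moser}
Let $\sigma,\sigma'$ be invariant symplectic forms on $M^{\leq t}$, with $t$ regular, that have moment map $\Phi$ and agree near $P$. If they tame a common field, they are isotopic.
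\end{Lemma}

\begin{proof}
All convex combinations of $\sigma$ and $\sigma'$ are symplectic. By \S\ref{morse}(1) their equivariant classes agree, so $\sigma'-\sigma=d\beta$ with $\beta$ basic. Since $\beta(\xi)=0$, Moser's vector field is tangent to the level sets of $\Phi$, and so its flow exists.
\end{proof}

\begin{Lemma}\label{path}
Let $\sigma$ be an invariant symplectic form with moment map $\Phi$ on a neighbourhood of $M^{\leq\lambda}$. Let $\bJ^s$, $0\leq s\leq1$, be a continuous path of fields there, independent of $s$ near $P$, such that $\sigma$ tames $\bJ^0$. Suppose that for every $s$ and every $u\leq\lambda$ there is a basic one-form $\beta$ near $\Phi^{-1}(u)$, vanishing near $P$, such that $\sigma+d\beta$ tames $\bJ^s$ along $\Phi^{-1}(u)$. Then, on some $M^{\leq\lambda+\varepsilon}$, the form $\sigma$ is isotopic to a form that tames $\bJ^1$ and equals $\sigma$ near $P$.
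\end{Lemma}

\begin{proof}
Fix $s$. A form $\beta$ that works on one level works on nearby levels. Choose finitely many such forms $\beta_i$ and a subordinate partition of unity $\chi_i$ on $\R$, and put
$$\sigma^s=\sigma+d\Big(\sum(\chi_i\circ\Phi)\,\beta_i\Big).$$
On $\ker d\Phi$ this is a convex combination of the forms $\sigma+d\beta_i$. So it tames $\bJ^s$ on some $M^{\leq\lambda+\varepsilon}$, and hence it tames $\bJ^{s'}$ for $s'$ near $s$. Cover $[0,1]$ by finitely many of these intervals and apply Lemma~\ref{moser} repeatedly.
\end{proof}

\section{The tame cone of a reduced space}

For an almost complex orbifold $(X,J)$, let $\K(X,J)\subset H^2(X;\R)$ be the open convex cone of classes of closed forms that tame $J$. We identify homology and cohomology by Poincar\'e duality. An almost complex structure on a reduced space is \textbf{adapted} if it is integrable near $\Delta$.

\begin{Lemma}\label{adapted}
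Let $X$ be a regular reduced space.
\begin{enumerate}
\item Let $A$ be a disjoint union of finitely many points and descending spheres, with a complex structure near $A$ that is standard near the spheres. Let $\sigma_u$ be a compact path of symplectic forms on $X\smallsetminus A$ that tame this structure on a fixed neighbourhood of $A$. Then there is a path of adapted structures $J_u$, tamed by $\sigma_u$ and equal to the given one near $A$, whose germs along $\Delta\cup A$ differ only by an isotopy of $X$. The initial structure may be prescribed.
\item Two adapted structures tamed by the same form are joined by a path of such structures.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Choose linear complex orbifold charts at the zero-dimensional strata and at the isolated points of $\Delta\cap A$, holomorphic wherever a structure is given. On each isotropy curve not contained in $A$, choose a complex structure, a tubular neighbourhood, and a holomorphic structure on the normal orbibundle, all agreeing with these charts. This defines an integrable germ along $\Delta$; call such a germ linear. If an initial structure is prescribed, use its germ instead.

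Along an isotropy curve, the tangent and normal planes are distinct isotypic summands for the stabilizer. They are therefore orthogonal for every orbifold symplectic form. So taming there is only a condition on orientations, and one germ serves for all $u$. At an isolated point of $\Delta$ outside $A$, take a path of invariant tame structures with constant coefficients in the chart; these differ by a path of equivariant linear maps. The germs extend over $X$ because the space of tame structures on a vector space is contractible.

(2) Given an adapted structure, choose holomorphic linearizing charts and tubular neighbourhoods as above. Rescaling the fibres of the tubular neighbourhoods deforms its germ to a linear one, and changes nothing near the centres of the charts. Any two linear germs are joined by a path, since the charts can be joined and the remaining choices form contractible spaces. Now extend over $X$ as before.
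\end{proof}

\begin{noTitle}{\bf Resolutions.}
If $J$ is adapted, then near $\Delta$ the underlying space of $X$ is a complex surface with cyclic quotient singularities. A \textbf{resolution} $\pi\colon W\to X$ is obtained by resolving these singularities, and possibly blowing up further points where $J$ is integrable. It is a smooth almost complex manifold. Since the curves contracted by $\pi$ have a negative definite intersection matrix, we can fix a combination $F$ of them that has negative intersection with each of them. The same definitions apply to a critical reduced space $X_\lambda$ when $J$ is standard near $A$, and then a resolution of $X_t$ is also a resolution of $X_\lambda$.
\end{noTitle}

\begin{Lemma}\label{transfer}
A class $\alpha$ lies in $\K(X,J)$ if and only if $\pi^*\alpha-\varepsilon F$ lies in $\K(W,J)$ for all small $\varepsilon>0$.
\end{Lemma}

\begin{proof}
We use Sullivan's criterion \cite{Su}: a class is tame exactly if it is positive on every non-zero closed positive current of bidimension $(1,1)$. This holds on orbifolds too. Indeed, if no form $\sigma+d\beta$ is tame, the Hahn--Banach theorem gives a non-zero positive current $T$ that vanishes on exact forms and has $T(\sigma)\leq0$.

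Where $J$ is integrable, closed positive currents have local plurisubharmonic potentials. Pulling these back, a closed positive current $T$ on $X$ gives one on $W$, in the class $\pi^*[T]$. This class is orthogonal to $F$, which proves the ``if'' direction.

Conversely, let $T$ be a closed positive current on $W$. Away from the contracted curves, its local potentials define a closed positive current on $X$ minus finitely many points. This current extends over these points, and its class is $\pi_*[T]$. So if $\alpha$ is tame, then $\pi^*\alpha\cdot T\geq0$, with equality only if $T$ is a non-negative combination of contracted curves. In that case $-F\cdot T>0$ unless $T=0$. The closed positive currents of mass one form a compact set, so $\pi^*\alpha-\varepsilon F$ is positive on all of them when $\varepsilon$ is small.
\end{proof}

By openness and convexity of taming, the forms that tame the members of a path of tamed structures are all deformation equivalent.

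\begin{Lemma}\label{rational}
If $J$ is adapted and tamed by $\omega_t$, every resolution of $(X_t,J)$, with any taming form, is a rational symplectic four-manifold.
\end{Lemma}

\begin{proof}
Rationality is preserved by deformation, blowup and blow down \cite{Mc90}. By Lemmas~\ref{adapted} and \ref{transfer}, the assertion is therefore independent of $J$, of the resolution, and of $t$ within an interval of regular values. It holds near the minimum, where $X_t$ is a weighted projective plane. At a non-extremal critical value $\lambda$, choose an adapted structure on $X_\lambda$ that is tamed by $\omega_\lambda$ and standard near $P$. It induces tamed adapted structures on $X_{\lambda\pm\varepsilon}$. Their resolutions both resolve $X_\lambda$, so they differ by blowups and blow downs.
\end{proof}

\begin{Facts}\label{facts}
Let $(W,\tau)$ be a rational symplectic four-manifold and let $J$ be tamed by $\tau$. For $B\in H_2(W;\Z)$ put $d(B)=\frac12(B^2+c_1(B))$. A \textbf{$J$-cycle} is a sum of irreducible $J$-holomorphic curves with positive integer multiplicities. A class is \textbf{exceptional} if it contains an embedded symplectic sphere of square $-1$.
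\begin{enumerate}
\item The set of exceptional classes is invariant under deformation, and distinct exceptional classes intersect non-negatively. Each of them contains a $J$-cycle. An embedded $J$-sphere of square $-1$ is unique in its class and persists smoothly when $J$ is perturbed \cite{Mc90,MS}.
\item Suppose that $B^2\geq0$, $d(B)\geq0$, $\tau(B)>0$, and $B\cdot E\geq0$ for all exceptional $E$. Then $B$ has non-zero Gromov--Taubes invariant, so any $d(B)$ points lie on a $J$-cycle in the class $B$ \cite{Ta,LL}.
\item If $Z$ is a connected embedded $J$-curve, $s\geq0$, and $([\tau]+sZ)\cdot Z>0$, then $[\tau]+sZ\in\K(W,J)$. This is tame inflation \cite{Mc01,Bu}; a complete proof is in \cite{CPP}.
\end{enumerate}
Since $b^+(W)=1$, we also have the light cone lemma: a class in the forward positive cone pairs positively with every non-zero class in its closure.
\end{Facts}

\begin{noTitle}\label{generic}{\bf Generic structures.}
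Let $S\subset W$ be a finite union of embedded curves $S_i$, holomorphic for a tamed structure that is integrable near $S$. For each $i$, choose a small holomorphic disc that meets $S$ once, transversally, at a point of $S_i$. Let $U$ be a closed regular neighbourhood of $S$ that misses the boundaries of these discs, possibly together with finitely many small disjoint balls. Let $\Sigma$ be the set of combinations $\sum n_iS_i$ with integers $n_i\geq0$. Intersecting with the discs shows that every curve contained in $U$ has its class in $\Sigma$.

Let $\J$ be a path component of the space of tamed structures that agree with the given one on $U$. Call $J\in\J$ \textbf{generic} if, for each $B\notin\Sigma$ and each $g$, the simple $J$-curves of genus $g$ in the class $B$ lie in countably many smooth families of real dimension at most
$$2\big(c_1(B)+g-1\big)+1.$$
These curves leave $U$, so standard transversality \cite{MS} applies to them: a path in $\J$ can be perturbed, fixing its ends, so that \textit{all} of its interior points are generic. The extra $1$ accounts for the parameter of the path.
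\end{noTitle}

\begin{Lemma}\label{decompose}
Let $J$ be generic. The class of every $J$-cycle is a sum of classes of embedded $J$-curves, each of which is a component of $S$, is an exceptional sphere, or has non-negative square.
\end{Lemma}

\begin{proof}
By Gromov compactness, we may argue by induction on area. It suffices to treat an irreducible curve of genus $g$ in a class $B\notin\Sigma$. The adjunction formula gives $c_1(B)+g-1=d(B)-\delta$, where the integer $\delta\geq0$ vanishes exactly for embedded curves. By genericity, $d(B)\geq\delta\geq0$.

If $B^2<0$, then $1\leq-B^2\leq c_1(B)=B^2+2-2g-2\delta\leq1$. So the curve is an embedded exceptional sphere.

If $B^2\geq0$, then $B$ meets every $J$-cycle non-negatively, and Fact~\ref{facts}(2) applies. The non-embedded irreducible curves in the class $B$ lie in families of dimension less than $2d(B)$. By Sard's theorem, there are $d(B)$ points that do not all lie on any one of them. A $J$-cycle in the class $B$ through these points is either a single embedded curve or a sum of curves of smaller area. In the second case the induction hypothesis applies.
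\end{proof}

\begin{Proposition}\label{cone}
Let $J\in\J$ be generic.
\begin{enumerate}
\item For every $J'\in\J$, we have $\K(W,J')\subset\K(W,J)$.
\item Every exceptional class $E$ with $E\cdot S_i\geq0$ for all $i$ contains an embedded $J$-sphere.
\end{enumerate}
\end{Proposition}

\noindent Part (2) is essentially contained in \cite{MO}.

\begin{proof}
(1) Write $\K=\K(W,J)$. Both cones are open and convex, so it suffices to show that every rational class $\alpha\in\K(W,J')$ lies in the closure $\overline\K$. The class $\alpha$ is positive on the $S_i$, on exceptional classes, and, by the light cone lemma, on $J$-curves of non-negative square. Apply Fact~\ref{facts}(2) and Lemma~\ref{decompose} to a large multiple of $\alpha$. We get $\alpha=\sum m_iB_i$, where $m_i>0$ and the $B_i$ are embedded $J$-curves with $\alpha\cdot B_i>0$.

Fix $\eta\in\K$. Among the vectors $x$ with $0\leq x_i\leq m_i$ for which
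$$Q=\eta+\sum x_iB_i\in\overline\K,$$
choose one that maximizes $\sum x_i$. Put $R=\sum(m_i-x_i)B_i$, so that $Q+R=\eta+\alpha$. If $x_i<m_i$, then $Q\cdot B_i=0$; otherwise Fact~\ref{facts}(3), applied to classes in $\K$ near $Q$, would let us increase $x_i$. Hence $Q\cdot R=0$. If $R\neq0$, it follows that $R^2=(\eta+\alpha)\cdot R>0$. This contradicts the light cone lemma, because $Q\neq0$ lies in the closed positive cone. So $\eta+\alpha\in\overline\K$. Now let $\eta$ tend to zero.

(2) Write $E=\sum B_i$ as in Lemma~\ref{decompose}. We have $E\cdot B_i\geq0$ unless $B_i=E$. This holds by hypothesis for components of $S$, and by Fact~\ref{facts}(1) and positivity of intersections for the other curves. Since $E^2=-1$, some $B_i$ equals $E$.
\end{proof}

\section{Descending spheres and their isotopies}

\begin{noTitle}\label{local}{\bf Proper transforms.}
Let $C$ be a descending sphere with $\gcd(b,c)=1$. It meets $\Delta$ at most at its two poles, whose stabilizers are $\Z_b$ and $\Z_c$. At the first pole there are orbifold coordinates $(z,w)$ in which $C=\{w=0\}$ and $\Z_b$ acts with weights $(1,r)$, where $0\leq r<b$ and $a+rc\equiv0\pmod b$. The functions
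\begin{equation}\label{chart}
z^b,\qquad w/z^r
\end{equation}
are coordinates on the minimal resolution. If $r>0$, then $\{z^b=0\}$ is the first curve of the Hirzebruch--Jung chain, minus one point. If $r=0$ and $b>1$, it is an isotropy curve.
\end{noTitle}

\begin{Lemma}\label{minusone}
If $\gcd(b,c)=1$ and the fixed point is not resonant, the proper transform of $C$ in the minimal resolution has square $-1$.
\end{Lemma}

\begin{proof}
Let $r$ and $r'$ be the integers attached to the two poles. We have $C^2=-a/bc$, and $w=(w/z^r)(z^b)^{r/b}$. So the proper transform has square $-m$, where
$$m=\frac a{bc}+\frac rb+\frac{r'}c>0.$$
Equivalently, $a=\big((m-1)c-r'\big)b+(b-r)c$. If $m\geq2$, both coefficients are positive, and the point is resonant.
\end{proof}

Suppose that $\lambda$ is a non-extremal critical value of both $M$ and $M'$, and that $t$ is close to $\lambda$ for both. Suppose we are given a weight-preserving bijection between the fixed points at level $\lambda$. The Darboux charts then give an isomorphism $\kappa$ between neighbourhoods of the descending discs. A bar will denote the induced map on reduced spaces at level $t$.

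\begin{Proposition}\label{isotopy}
Assume that no fixed point at level $\lambda$ is resonant. Let $f\colon M^{\leq t}\to M'^{\leq t}$ be an isomorphism such that
\begin{enumerate}
\item[(i)] $\bar f(x)$ and $\bar\kappa(x)$ lie in the same stratum, for every $x\in A$; and
\item[(ii)] $\bar f(C)$ and $\bar\kappa(C)$ are rationally homologous, for every descending sphere $C\subset A$.
\end{enumerate}
Then $h\circ\bar f=\bar\kappa$ near $A$, for some Hamiltonian diffeomorphism $h$ of $X'_t$.
\end{Proposition}

\begin{proof}
We modify $\bar f$ by a sequence of Hamiltonian isotopies. If $C$ is an isotropy curve, then $\bar f(C)=\bar\kappa(C)$ by (i). Call the other descending spheres free.

\smallskip\noindent\textsc{Step 1: The poles.}
Hamiltonian isotopies act transitively on tuples of distinct points in a stratum. So by (i) we can arrange that $\bar f(x)=\bar\kappa(x)$ at every pole $x\in\Delta$ of a free sphere. Both maps are induced by equivariant maps, so their germs at $x$ differ by a symplectic germ that commutes with the stabilizer. Rescaling joins this germ to its derivative. The centralizer of a finite cyclic group in $\mathrm{Sp}(4,\R)$ is a product of symplectic groups and groups $\mathrm U(p,q)$, so it is connected. We may therefore assume that $\bar f=\bar\kappa$ near these poles.

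\smallskip\noindent\textsc{Step 2: The free spheres.}
By Lemma~\ref{adapted}, choose a tame integrable germ along the non-free locus of $X'_t$ that is standard near these poles. Extend it in two ways, to $\omega'_t$-tame structures $J_0$ and $J_1$ for which the free spheres $\bar f(C)$, respectively $\bar\kappa(C)$, are holomorphic. Let $W$ be the minimal resolution, blown up at any remaining points where two isotropy curves meet. Let $S$ be the preimage of the non-free locus.

The proper transforms of $\bar f(C)$ and $\bar\kappa(C)$ have the same intersections with the contracted curves. By (ii) they lie in the same class $E$, which is exceptional by Lemma~\ref{minusone}. It has intersection number one with a single component of $S$ for each singular pole, and zero with all the others. The two poles cannot lie on one isotropy curve, because $b$ and $c$ are coprime.

Join $J_0$ to $J_1$ by a path of $\omega'_t$-tame structures $J_s$, fixed near $S$ and generic for $0<s<1$. By Proposition~\ref{cone}(2) and Fact~\ref{facts}(1), the class $E$ contains a smooth family of embedded $J_s$-spheres $E_s$. By positivity of intersections, $E_s$ crosses each of the distinguished components of $S$ once, transversally, and misses the others.

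We check that the images $C_s\subset X'_t$ are suborbifolds, using the notation of \S\ref{local}. If $r>1$, the point missing from the chart \eqref{chart} lies on another component of $S$: either the next curve of the chain or, when $r$ divides $b$, the isotropy curve $\{z=0\}$. So $E_s$ is locally a graph in this chart, and $C_s$ is the smooth invariant curve $w=z^rg_s(z^b)$, with $g_s$ holomorphic. If $r=1$, the same holds after a linear change of $(z,w)$. If $r=0$, it holds in a chart centred at the point where $E_s$ crosses the isotropy curve; the stabilizer there is $\Z_b$, since $E_s$ misses the curves over points of this isotropy curve with larger stabilizer.

Thus $C_s$ is an isotopy of symplectic suborbifolds from $\bar f(C)$ to $\bar\kappa(C)$. By the same intersection numbers, different descending spheres stay disjoint. After extending these isotopies, we have $\bar f(C)=\bar\kappa(C)$ for every $C$.

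\smallskip\noindent\textsc{Step 3: The germs.}
Consider the germ of $\bar\kappa^{-1}\bar f$ along a descending sphere $C$. Its restriction to $C$ is an area-preserving map of a sphere that fixes at most two marked points, so it is symplectically isotopic to the identity. After we extend this isotopy, the normal derivative is homotopic to a map $C\to S^1$, which is null-homotopic. A symplectic germ whose derivative along $C$ is the identity is joined to the identity by rescaling and Moser's argument. These isotopies of germs are Hamiltonian, since $H^1(C;\R)=0$, so they can be cut off.

Finally, treat the isolated points of $A$ as in Step 1, working in the complement of the spheres. Removing the spheres does not disconnect the strata of these points.
\end{proof}

The next result is the one instance of rigidity that we need; compare \cite{Mc09}.

\begin{Proposition}\label{top}
Let $\psi$ be a symplectomorphism of a weighted projective plane $\CP(a,b,c)=S^5/S^1$, with $\gcd(a,b,c)=1$, that is induced by an equivariant diffeomorphism of $S^5$. Then $\psi$ is Hamiltonian.
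\end{Proposition}

\begin{proof}
We first make $\psi$ the identity near a coordinate line $L$. If there is an isotropy curve, let $L$ be one. It is preserved by $\psi$, since different isotropy curves have different stabilizers, and Step 3 above applies.

Otherwise, order the weights so that $a\geq b\geq c$, and let $L=\CP(a,b)$. As in Lemma~\ref{minusone}, its proper transform has square $(c-rb-r'a)/ab$, with $0\leq r<a$ and $0\leq r'<b$. If $c<b$, this integer is non-zero and lies strictly between $-2$ and $1$, so it equals $-1$. Then Steps 1--3 apply to $L$ and $\psi(L)$. If $c=b$, then $b=c=1$ and the square is $0$ or $1$. In this case, first make $\psi$ the identity near one or two smooth points of $L$, respectively. Blow up these points when forming $W$, and include the resulting curves in $S$. The proper transform is then exceptional, and Steps 1--3 apply again.

The complement of $L$ is the quotient of an open ellipsoid in $\C^2$ by a cyclic group $G$ of diagonal unitary matrices. So $\psi$ is now a $G$-equivariant compactly supported symplectomorphism of the ellipsoid. By rescaling, it suffices to join it to the identity among such maps of $\C^2$. This is Gromov's theorem \cite{Gr}, \cite[\S9.5]{MS}, whose proof we recall in order to see that it is equivariant.

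Regard $\psi$ as a map of $S^2\times S^2$, with factors of equal area, that is the identity near the two spheres at infinity. Join the product structure to its pullback by $\psi$ through $G$-invariant tame structures that are standard near these spheres. The two foliations by holomorphic spheres give a canonical, hence equivariant, path of diffeomorphisms from the identity to $\psi$, fixing the spheres at infinity. Moser's argument with invariant primitives makes this path symplectic. It is then corrected near the spheres at infinity, as in Step 3. There is no obstruction, because the space of based $G$-invariant maps $S^2\to S^1$ is contractible.
\end{proof}

\section{Extending isomorphisms: Proof of Theorem~\ref{main}}\label{s:proof}

The following proposition replaces the rigidity assumption. It does not require non-resonance.

\begin{Proposition}\label{extend}
Let $0<t<\lambda<\max\Phi$, with no critical value in $[t,\lambda)$. If $\lambda$ is critical, let $t$ be close to $\lambda$; otherwise put $A=\emptyset$. Let $\sigma$ be an invariant symplectic form with moment map $\Phi$ near $M^{\leq\lambda}$. Assume that $\sigma=\omega$ on $M^{\leq t}$ and near $P$, and that the reduced forms $\sigma_u$, for $t\leq u\leq\lambda$, tame the standard structure on a fixed neighbourhood of $A$. Then $\sigma$ and $\omega$ are isotopic on some $M^{\leq\lambda+\varepsilon}$.
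\end{Proposition}

\begin{proof}
Identify the reduced spaces with $X=X_t$ as in \S\ref{crit}. Choose an adapted structure $J_t$ that is tamed by $\omega_t$ and standard near $A$. Let $W$ be a resolution; it is rational by Lemma~\ref{rational}. Let $S$ be the union of the curves in the preimage of $\Delta\cup A$, and let $U$ be a small neighbourhood of this preimage. We may take $J_t$ to be generic. Fix also a field on $M^{\leq t}$ that is tamed by $\omega$ and equals $J_t$ at level $t$.

By Lemma~\ref{adapted}, extend $J_t$ to a path of adapted structures $J_u$, $t\leq u\leq\lambda$, tamed by $\sigma_u$ and standard near $A$. Up to an isotopy of $X$, this is a path in the space $\J$ of \S\ref{generic}. (The last structure $J_\lambda$ is tamed on $X$ by $\sigma_u$, for $u$ near $\lambda$.) After a perturbation that fixes $J_t$, every $J_u$ is generic.

For $t\leq s\leq\lambda$, define a field $\bJ^s$ as follows. On $M^{\leq t}$ it is the chosen field. At level $u\in[t,\lambda]$ it is
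$$J_{\min(u,s)}.$$
Slightly above level $\lambda$, it is standard near $P$ and is transported from level $\lambda$ by the gradient flow elsewhere. These prescriptions agree, because the flow is holomorphic in the charts. The form $\sigma$ tames $\bJ^\lambda$. We check the hypothesis of Lemma~\ref{path} for the path from $\bJ^\lambda$ to $\bJ^t$.

For $u\leq s$, take $\beta=0$. Let $u>s$ be regular. By Proposition~\ref{cone}(1) and Lemma~\ref{transfer},
$$[\sigma_u]\in\K(X,J_u)\subset\K(X,J_s).$$
So some form $\sigma_u+d\beta$ tames $J_s$. Pull $\beta$ back to a neighbourhood of the level by the gradient flow.

It remains to treat a critical level $u=\lambda$. We use a standard gluing. Let $\varphi_1,\varphi_2$ be bounded, smooth, strictly plurisubharmonic functions on a punctured neighbourhood of the origin in $\C^2/\Z_a$, with coordinate $v$. Let $\chi$ be a cutoff function equal to one near the origin. For $\delta$ small and then $K$ large, the regularized maximum of
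$$\varphi_1+\delta\chi\log|v|\qquad\text{and}\qquad\varphi_2-K$$
is strictly plurisubharmonic. It equals $\varphi_2-K$ near the origin, and it equals $\varphi_1$ outside the support of $\chi$. So we can replace $dd^c\varphi_1$ by $dd^c\varphi_2$ near the origin, by adding an exact form and without losing positivity.

Replacing the potential $\varphi$ of \S\ref{crit} by $|v|^2$ at each fixed point turns $\sigma_\lambda$ into a smooth form on the orbifold $X_\lambda$ that tames $J_\lambda$. Since $W$ resolves $X_\lambda$, Proposition~\ref{cone}(1) and Lemma~\ref{transfer} give a cohomologous form $\rho$ that tames $J_s$. Near a fixed point, write $\rho-dd^c|v|^2=d\gamma$ with $\gamma=O(|v|)$. Choose a cutoff function $\chi$ for which $|v|\,|d\chi|$ is uniformly small. Then
$$\rho-d(\chi\gamma)=(1-\chi)\rho+\chi\,dd^c|v|^2-d\chi\wedge\gamma$$
tames $J_s$ and equals $dd^c|v|^2$ near the point. Now replace $|v|^2$ by $\varphi$ again. The result is a form $\sigma_\lambda+d\beta$ on $X_\lambda\smallsetminus P$ that tames $J_s$ and equals $\sigma_\lambda$ near $P$. Punctured neighbourhoods of these points have $H^1(\,\cdot\,;\R)=0$, so we may take $\beta$ to vanish near $P$. Pull it back as before.

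By Lemma~\ref{path}, $\sigma$ is isotopic to a form that tames $\bJ^t$ and equals $\omega$ near $P$. The field $\bJ^t$ does not depend on $\sigma$, so the same is true of $\omega$. Lemma~\ref{moser} completes the proof.
\end{proof}

\begin{Lemma}\label{steps}
Let $f\colon M^{\leq t}\to M'^{\leq t}$ be an isomorphism, with $t$ regular.
\begin{enumerate}
\item If $[t,\lambda]$ contains no critical value of $M$ or $M'$, there is an isomorphism $M^{\leq\lambda}\to M'^{\leq\lambda}$.
\item Under the hypotheses of Proposition~\ref{isotopy}, there is an isomorphism $M^{\leq\lambda+\varepsilon}\to M'^{\leq\lambda+\varepsilon}$ that induces the given bijection at level $\lambda$.
\item If $M^{\geq t}$ and $M'^{\geq t}$ lie in the charts at the maxima, and the maxima have the same weights and moment value, there is an isomorphism $M\to M'$.
\end{enumerate}
In each case, the restriction of the new isomorphism to $M^{\leq t}$ is equivariantly isotopic to $f$ through level-preserving maps.
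\end{Lemma}

\begin{proof}
(1) Extend $f$ to a level-preserving equivariant diffeomorphism, and apply Proposition~\ref{extend} to the pullback of $\omega'$.

(2) A Hamiltonian isotopy of $X'_t$ lifts to an equivariant Hamiltonian isotopy of $M'$, by extending its Hamiltonians to invariant functions. So by Proposition~\ref{isotopy} we may assume that $\bar f=\bar\kappa$ near $A$. On the part of level $t$ over a neighbourhood of $A$, the maps $f$ and $\kappa$ differ by an invariant function with values in $S^1$. This function is null-homotopic, because the components of $A$ are simply connected. Hence we can multiply $f|_{\Phi^{-1}(t)}$ by a null-homotopic invariant function so that it agrees with $\kappa$ there.

The gradient flows extend the resulting map to a level-preserving equivariant diffeomorphism $g$ over $[t,\lambda+\varepsilon]$, equal to $\kappa$ near the descending and ascending discs. Interpolate between $f$ and $g$ in a thin collar above level $t$, keeping the induced maps of reduced spaces $C^1$-close to $\bar f$. The pullback of $\omega'$ then satisfies the hypotheses of Proposition~\ref{extend}.

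(3) Let $\kappa\colon M^{\geq t}\to M'^{\geq t}$ be given by the charts. By Proposition~\ref{top}, we may assume that $\bar f=\bar\kappa$. Since $H^1(X_t;\R)=0$, we can interpolate between $f$ and $\kappa$ in a thin collar as in (2). The pullback of $\omega'$ equals $\omega$ outside the collar, and its reduced forms are close to those of $\omega$ inside it. Now apply Lemma~\ref{moser} on $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Clearly (3) implies (2) and (4).

\smallskip\noindent(1) $\Rightarrow$ (3). Let $p\mapsto p'$ be an isomorphism of decorated fixed sets. The charts at the minima give an isomorphism $M^{\leq t}\to M'^{\leq t}$ for small $t$. We extend it upwards by Lemma~\ref{steps}, so that it always induces $p\mapsto p'$. We need only check conditions (i) and (ii) of Proposition~\ref{isotopy}, for such an isomorphism $f$ and for $t$ close to a non-extremal critical value $\lambda$.

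Let $x\in A$ have stabilizer $\Z_k$ and come from the descending disc of $p$. If $k=1$, then (i) is clear. Otherwise, the orbit $x$ lies in the component $N$ of $M^{\Z_k}$ that contains $p$. Let $q$ be the minimum of $N$. By hypothesis, $p'$ and $q'$ lie in one component $N'$ of $M'^{\Z_k}$. Level sets and sublevel sets of moment maps are connected, so $f$ maps $N\cap M^{\leq t}$ into $N'$. Thus $\bar f(x)$ and $\bar\kappa(x)$ are points with stabilizer $\Z_k$ in the reduced space of $N'$, which is a point or a connected surface. This proves (i).

Let $C$ be the descending sphere of $p$. The descending disc of $p$ is a closed submanifold of codimension two in $M^{\geq t}$. By \S\ref{morse}(1), its equivariant Thom class extends to a class $\theta\in H^2_{S^1}(M;\Q)$. The value of $\theta$ at $p$ is the positive weight, and $\theta$ vanishes at the other fixed points above level $t$. By hypothesis, there is $\theta'\in H^2_{S^1}(M';\Q)$ with the same values as $\theta$ at all corresponding fixed points. Injectivity on $M'^{\geq t}$ shows that $\theta'$ restricts there to the Thom class of the descending disc of $p'$. Injectivity on $M^{\leq t}$ shows that $f^*\theta'=\theta$ there. Restricting to level $t$ gives (ii).

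\smallskip\noindent(2) $\Rightarrow$ (1). An equivariant diffeomorphism preserves the partitions, the equivariant cohomology, and the absolute values of the weights. If it preserves the symplectic class, it preserves the normalized moment values of the fixed points. By \S\ref{morse}(2), it then preserves the number and the product of the negative weights at each fixed point. As there are only three weights, these data determine them.

\smallskip\noindent(4) $\Rightarrow$ (1). By localization, the algebra homomorphisms $H^*_{S^1}(M;\Z)\to H^*_{S^1}(\mathrm{pt};\Z)$ are exactly the restrictions to the fixed points. So an isomorphism as in (4) induces a bijection of fixed sets that preserves moment values, weights, and the image of $H^2_{S^1}$.

Let $\ell$ be a prime. The weights are pairwise coprime, so the components of $M^{\Z_\ell}$ are points and spheres. Restrictions to the two poles of such a sphere agree modulo $\ell$. Restrictions to points in different components do not, by the localization theorem with $\Z/\ell$ coefficients. The bijection therefore preserves the partition for $\ell$. A weight $\pm k$ at $p$, with $k\geq2$, spans a sphere that is a component of $M^{\Z_\ell}$ for any prime $\ell$ dividing $k$. Hence all the partitions are preserved. Finally, a symplectomorphism that induces this bijection induces the given algebra isomorphism, by \S\ref{morse}(1).
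\end{proof}

\section{Finitely many manifolds with given weights and moment values}\label{s:finite}

\begin{proof}[Proof of Theorem~\ref{finite}]
Consider all the manifolds with the given list, and choose a regular value between each pair of consecutive critical values. We show by induction that, for each chosen value $t$, the sets $M^{\leq t}$ fall into finitely many isomorphism classes. For the first value there is one class, by Lemma~\ref{steps}(1).

Fix one class at $t$, and identify its members with a single model, with reduced space $X$. Let $\lambda$ be the next critical value, and suppose that it is not the maximum. Each manifold in this class determines, by the gradient flow, the strata of $X$ that meet each component of $A$, and the classes of the descending spheres. If these data agree for two manifolds, then Lemma~\ref{steps}(1) and (2) show that the manifolds are isomorphic up to the next chosen value.

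There are finitely many choices of strata. The class of a descending sphere $C$ lies in the image of $H_2(X;\Z)$, which is a lattice in $H_2(X;\R)$. Its square is $-a/bc$. The pairing $[\omega_u]\cdot C$ is an affine function of $u\in[t,\lambda)$, by the Duistermaat--Heckman theorem, and near $\lambda$ it is determined by the weights. So $[\omega_t]\cdot C$ is determined too. By Lemma~\ref{rational}, the intersection form is negative definite on the orthogonal complement of $[\omega_t]$. Only finitely many lattice points therefore have the prescribed square and area.

This completes the induction. By Lemma~\ref{steps}(1) and (3), the isomorphism class of $M^{\leq t}$ at the last chosen value determines $M$.
\end{proof}

\end{document}
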